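\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{teoA}{Theorem \ref{comp}}
\newtheorem*{teoB}{Theorem \ref{all}}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}^3}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Dihedral angles and the maximum volume of hyperbolic polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, among proper hyperbolic polyhedra with a given $1$-skeleton, smaller dihedral angles always give larger volume. The angles may be obtuse, and the vertices may be real, ideal or hyperideal, of any valence. Belletti's bound by the volume of the rectification is the limiting case of zero angles. We also show that his bound holds for every convex projective polyhedron.

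The comparison is proved by maximizing the difference of the two volumes over a class of pairs that is closed under degeneration. A positive maximum would force the edge lengths of the two polyhedra to be proportional, and this contradicts Cauchy's arm lemma.
\end{abstract}
\tableofcontents

\section{Introduction}

In \cite[Theorem 4.2]{bel}, Belletti shows that for a $3$-connected planar graph $\Gamma$ the volumes of the proper generalized hyperbolic polyhedra with $1$-skeleton $\Gamma$ have supremum $\vol(\overline\Gamma)$. Here $\overline\Gamma$ is the rectification of $\Gamma$, the realization whose dihedral angles are all $0$.

One may ask whether every polyhedron has the same extremal property, that is, whether it has maximal volume among the polyhedra whose angles are at least its own. Our main result says that it does. We write $\theta_e$ for the interior dihedral angle at the edge $e$.

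\begin{teoA}
Let $P$ and $Q$ be proper polyhedra with the same $1$-skeleton. If $\theta_e(P)\geq\theta_e(Q)$ for every edge $e$, then
$$\vol(P)\leq\vol(Q).$$
If $Q$ has no ideal vertices, equality holds only when $P$ and $Q$ are isometric.
\end{teoA}

Letting the angles of $Q$ tend to $0$ gives back Belletti's theorem. For compact polyhedra without obtuse angles the inequality is due to Bezdek \cite{bez}. The equality case contains the hyperbolic Stoker conjecture, recently proved by Li and Xiang \cite{lx}; we do not use their theorem.

When $Q$ is the rectification, we can also remove every hypothesis on $P$ except convexity. It need not be proper, and its edges and faces need not meet $\h$.

\begin{teoB}
Every projective polyhedron $P$ with $1$-skeleton $\Gamma$ satisfies $\vol(P)\leq\vol(\overline\Gamma)$.
\end{teoB}

We do not settle the equality case of Theorem \ref{comp} when $Q$ has ideal vertices, nor whether that theorem holds for non-proper $P$.

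Section \ref{sec:def} fixes the definitions. Section \ref{sec:deform} studies the deformations that we use and the class of pairs over which we maximize. Theorem \ref{comp} is proved in Section \ref{sec:comp}. Theorem \ref{all} is proved, by an independent argument, in Section \ref{sec:all}.

\section{Generalized hyperbolic polyhedra and dual surfaces}\label{sec:def}

We use the Klein model, in which $\h$ is the open unit ball of $\R^3$. A point $x\in\h$ also stands for the unit vector of $\R^{3,1}$ that is a positive multiple of $(1,x)$, the form having signature $(-,+,+,+)$. A half-space is written $\{\ip{x}{n}\leq0\}$, with $n$ its outward unit normal.

\begin{dfn}
A \emph{projective polyhedron} is a compact convex polyhedron $P\subseteq\R^3$ with non-empty interior. We use the following terms, as in \cite{bel}.
\begin{itemize}
\item A vertex $v$ is \emph{real}, \emph{ideal} or \emph{hyperideal} according as $|v|<1$, $|v|=1$ or $|v|>1$.
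\item The \emph{truncation} of $P$ is the set of $x\in P\cap\h$ with $x\cdot v\leq1$ for all hyperideal $v$. Its hyperbolic volume is denoted $\vol(P)$.
\item $P$ is \emph{proper} if all its edges meet $\h$, and $w\cdot v<1$ whenever $w$ is real and $v$ is hyperideal.
\item The \emph{rectification} $\overline\Gamma$ is the projective polyhedron with $1$-skeleton $\Gamma$ whose edges are tangent to $\partial\h$.
\end{itemize}
We call $P$ \emph{compact} if all its vertices are real, and \emph{finite-volume} if none is hyperideal.
\end{dfn}

We write $\kappa_e=\pi-\theta_e$ for the exterior angle and $\ell_e$ for the length of $e$. A vertex of a proper polyhedron is real, ideal or hyperideal according as the sum of the $\kappa_e$ around it is less than, equal to or greater than $2\pi$. Truncation replaces each hyperideal vertex with a face orthogonal to its neighbors \cite[Section 2]{bel}. The truncation of $\overline\Gamma$ is an ideal right-angled polyhedron. It has a face for each vertex and each face of $\Gamma$, an edge for each incident vertex--face pair, and a cusp for each edge of $\Gamma$ \cite[Section 3.4]{bel}.

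The \emph{dual surface} $K^*$ of a compact polyhedron $K$ is the set of normals of its supporting half-spaces. The normals at a vertex $x$ form a convex polygon $x^*$, which we call a \emph{cell}, in an open hemisphere of the unit sphere of $x^\perp$. Its sides $e^*$ have lengths $\kappa_e$, and its angles are supplementary to the face angles at $x$. Thus $K^*$ is a spherical cone surface, with one cone point for each face. The sides of the cells form the dual graph $\Gamma_K^*$, whose vertices we call \emph{nodes}.

\begin{teo}[\cite{rh}]\label{rh}
A spherical cone metric on $S^2$ is the dual surface of a compact polyhedron if and only if all its cone angles and the lengths of all its closed geodesics exceed $2\pi$. The polyhedron is unique up to isometry.
\end{teo}

In particular $K^*$ is CAT(1). We use the following facts about CAT(1) spaces \cite{akp}. Local geodesics of length at most $\pi$ are minimizing, and balls of radius less than $\pi/2$ are convex and contractible. By \emph{Reshetnyak's theorem}, a loop of length $L<2\pi$ is the image of the boundary of a convex set $D\subseteq S^2$ under a $1$-Lipschitz map on $D$ that preserves lengths along the boundary. Such a loop lies in a closed ball of radius $L/4$.

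A \emph{triangulation} of $K^*$ always consists of non-degenerate convex spherical triangles and has all the cone points among its vertices. The notation $K_j\to K$ means Hausdorff convergence with a bounded number of faces.

\begin{oss}\label{conv}
Euclidean unit normals identify every dual surface with $S^2$. If $K_j\to K$, with all polyhedra compact, the distance functions converge uniformly. Indeed, the metrics are uniformly comparable to the round one and converge off $\Gamma_K^*$, which bounds the limit distances from above. A shortest path in $K_j^*$ consists of boundedly many arcs and subconverges to a path in $K^*$ of the limiting length, which bounds them from below. There are two consequences.

(a) Let $T$ triangulate $K^*$. Approximate its vertices by points of $K_j^*$ that include all the cone points. For large $j$ the corresponding geodesics form an isomorphic graph, whose complementary discs are close to the triangles of $T$ and contain no cone points. So $T$ \emph{persists} as a triangulation of $K_j^*$.

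(b) Let $T_j$ triangulate $K_j^*$ with at most $N$ vertices and with triangles of diameter at most $d<\pi$. Along a subsequence each triangle converges to a triangle, a segment or a point. The non-degenerate limits tile $K^*$, and their interiors miss the limit edges. Subdivide them using the limit vertices on their sides. This gives a triangulation of $K^*$ with at most $N$ vertices in which each limit edge is an edge path.
\end{oss}

\section{Deformations of polyhedra and the volume function}\label{sec:deform}

\subsection{Changing the dihedral angles}

\begin{lem}\label{angles}
Triangulate the faces of a compact polyhedron by diagonals, regarded as edges with $\kappa_e=0$. Every small change of the $\kappa_e$ that keeps them non-negative is realized by a smooth motion of the vertices. The result is a compact polyhedron whose edges are those with $\kappa_e>0$, and
\begin{equation}\label{schl}
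d\vol=\tfrac12\sum_e\ell_e\,d\kappa_e.
\end{equation}
\end{lem}

This is known. A motion of the $n$ vertices that fixes all $3n-6$ angles to first order keeps the faces planar to first order, so it is trivial by the theorem of Mazzeo and Montcouquiol \cite[Theorem 1]{mm}. The inverse function theorem then applies; see \cite[Lemma 2.1]{lx} for this formulation. Equation \eqref{schl} is the Schl\"afli formula.

Put $M(K)=\frac12\sum_e\ell_e\kappa_e$. The difference $M(K)-\vol(K)$ is the measure of the set of planes meeting $K$, normalized to be $\pi L$ for a segment of length $L$ \cite{san}. Hence $M$ is continuous and $M(K)\geq\pi\operatorname{diam}K$. The same inequality holds for Euclidean polyhedra.

\subsection{Changing the dual metric}

In this subsection $K$ is compact, and $T$ is a triangulation of $K^*$ whose vertices are all cone points. Let $l$ be its vector of edge lengths.

\begin{lem}\label{diff}
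For $l'$ near $l$, the surface with edge lengths $l'$ is dual to a compact polyhedron $K'$ near $K$, and
$$\vol(K')-\vol(K)=\tfrac12\sum_e\ell_e(K)\,(\kappa'_e-\kappa_e(K))+o(|l'-l|).$$
The sum is over the edges of $K$, and $\kappa_e'$ is the new distance between the endpoints of $e^*$.
\end{lem}
\begin{proof}
Changing $T$ is a smooth change of coordinates, so assume that $T$ is obtained by adding diagonals to the cells. Perturb the normals $n=(n_f)$ of the $F$ faces to $n'$. Let $L(n')$ be the edge lengths of $T$ in the new dual surface, and let $L_0(n')=(\arccos\ip{n'_f}{n'_g})_{fg\in T}$. Each cell $x^*$ gets subdivided by diagonals, possibly not those of $T$. However, the normalized projections to $x^\perp$ of the $n_f'$ with $f\ni x$ span a spherical polygon, and projecting changes their Gram matrix by $O(|n'-n|^2)$. Hence $L=L_0+O(|n'-n|^2)$.

Assume $0$ is interior to $K$ and write $n_f=c_f(1,p_f)$, so that the $p_f$ are the vertices of the Euclidean polar polytope. Encode a variation $\dot n_f$ by the vector $w_f$ with $\ip{\dot n_f}{(1,p)}=c_f\,w_f\cdot(p-p_f)$. Then $dL_0(\dot n)=0$ means that $(w_f-w_g)\cdot(p_f-p_g)=0$ on the edges of $T$. Convex polytopes with faces triangulated by diagonals are infinitesimally rigid \cite[Chapter 10]{ale}, so this kernel has dimension $6$.

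Since $T$ has $3F-6$ edges, $dL_0$ is invertible on a slice transverse to the isometries. As $L$ is continuous, a degree argument shows that it takes each nearby value $l'$ at some $n'$ with $|n'-n|=O(|l'-l|)$. Finally, the volume is a $C^1$ function of $n'$. Formula \eqref{schl} holds on the dense set of simple polyhedra, and the new edges have lengths tending to $0$. So it gives the differential at $n$.
\end{proof}

\begin{lem}\label{chord}
Let $\Delta_t$ be the spherical triangle with sides $ta,tb,tc$. Take two boundary points, not on a common side, that divide their sides in fixed ratios. Their distance $d(t)$ satisfies $t\,d'(t)>d(t)$. Moreover the angles of $\Delta_t$ have positive derivative.
\end{lem}
\begin{proof}
It suffices to differentiate at $t=1$. Write $a=y+z$, $b=x+z$, $c=x+y$. The angle $\alpha$ opposite to $a$ satisfies
$$\tan^2\frac\alpha2=\frac{\sin ty\,\sin tz}{\sin tx\,\sin t(x+y+z)}.$$
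The function $g(u)=u\cot u$ is concave and decreasing on $[0,\pi)$. So $g(y)+g(z)\geq g(0)+g(y+z)>g(x)+g(x+y+z)$, which gives $\alpha'>0$.

Suppose that one point $p$ is a vertex and the other point $q$ lies on the opposite side. The chord splits $\Delta_t$ into two triangles, with angles $\gamma_1,\gamma_2$ at $p$. Consider the sum of their angles at $q$. It has positive derivative when all lengths are scaled. Its partial derivative in $d$ is $-(\cot\gamma_1+\cot\gamma_2)/\sin d<0$. The sum is constantly $\pi$, so $d'>d$.

If $p$ and $q$ are interior to the sides $uv$ and $uw$, apply this case to the chord $vq$, and then to the chord $qp$ of the triangle $uvq$. The claim follows because $|pq|$ increases with $|vq|$ when the other data are fixed.
\end{proof}

\begin{lem}\label{expand}
Let $X_t$ be the surface with edge lengths $tl$, where $t\geq1$ and all triangles have perimeter less than $2\pi$. Then $X_t$ is dual to a compact polyhedron $K_t$, and $\frac{d}{dt}\vol(K_t)\geq M(K_t)/t$.
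\end{lem}
\begin{proof}
By Lemma \ref{chord} the cone angles increase with $t$. Also, if $t<t_0$, a path of chords in $X_{t_0}$ corresponds to a path in $X_t$ that is at most $t/t_0$ times as long. So the derivative bound follows from Lemma \ref{diff}, which also shows that the existence of $K_t$ is an open condition.

Suppose that existence first fails at $t_0$. As a limit of CAT(1) spaces, $X_{t_0}$ is CAT(1). By Theorem \ref{rh} it has a closed geodesic $\gamma$ of length exactly $2\pi$, and $\gamma$ is isometrically embedded. The corresponding loops in $X_t$ are shorter than $2\pi$. Apply Reshetnyak's theorem to them and let $t\to t_0$. We obtain a $1$-Lipschitz map $D\to X_{t_0}$ from a convex set $D\subseteq S^2$, sending the boundary, of length at most $2\pi$, onto $\gamma$. Hence $\partial D$ is a great circle and $D$ is a hemisphere.

Any two points of $D$ lie on a half great circle with endpoints in $\partial D$, so the map is an isometric embedding. Thus $X_{t_0}$ contains an open ball of radius $\pi/2$ without cone points. This is impossible, since each point of a triangle is at distance less than $\pi/2$ from one of its vertices.
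\end{proof}

\subsection{Cutting off a vertex}

\begin{lem}\label{cut}
Let $K$ be a compact polyhedron.
\begin{itemize}
\item[(i)] For each $\epsilon>0$ there is a $(1+\epsilon)$-Lipschitz map $K^*\to S^2$ of degree one.
\item[(ii)] Let $z$ be interior to a cell $x^*$. For small $\tau>0$ there are polyhedra $K_\tau\to K$ with $\vol(K_\tau)=\vol(K)-O(\tau^3)$, and $1$-Lipschitz maps $K^*\to K_\tau^*$ tending to the identity. The cone points of $K_\tau^*$ are the images of $z$ and of the old cone points. Any fixed segment in $x^*$ from the boundary to the interior is shortened by at least $c\tau^2$, for some $c>0$.
\end{itemize}
\end{lem}
\begin{proof}
Suppose $K$ is the convex hull of a compact polyhedron $K'$ and a point $x\notin K'$. Let $w$ be a unit tangent vector at $x$ pointing to an interior point of $K'$, and let $g_t$ be the translations along this geodesic. For $n\in x^*$ put $b(n)=-\ip nw>0$. For $y\in\h$ we have $\frac{d}{dt}\ip{g_tn}{y}=-b(n)\ip{g_tx}{y}>0$. So there is a unique $t(n)\geq0$ with $g_{t(n)}n\in K'^*$. The function $t$ is piecewise smooth and vanishes on $\partial x^*$.

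Extended by the identity, $n\mapsto g_{t(n)}n$ is a map $K^*\to K'^*$. It has degree one, by the homotopy $g_{\lambda t(n)}n$ with $0\leq\lambda\leq1$. On $x^*$ it pulls the metric back to
\begin{equation}\label{static}
\ip{dn-b\,x\,dt}{dn-b\,x\,dt}=|dn|^2-b^2dt^2,
\end{equation}
so it is $1$-Lipschitz.

For (i), take a tiny tetrahedron inside $K$ and remove the vertices of $K$ one at a time until only the tetrahedron is left. Its dual surface is almost isometric to $S^2$.

For (ii), take $K'=K_\tau$ to be the intersection of $K$ with the half-space of normal $g_\tau z$. For a fixed interior point $n$ of $x^*$ we have $t(n)\geq c\tau$. Since $b$ is bounded below, \eqref{static} and the Cauchy--Schwarz inequality give the shortening.
\end{proof}

\subsection{Nets}

Let $Q$ be a finite-volume polyhedron, with $\Gamma_Q^*$ drawn on the sphere $\partial Q$, and let $0<s<1$. Suppose that $\phi$ maps $\Gamma_Q^*$ to a CAT(1) sphere and sends each edge $e^*$ to a path of length $l_e\leq s\kappa_e(Q)$. The boundary of each complementary disc goes to a loop of length at most $2\pi s$. Extend $\phi$ over the disc inside a ball of radius $s\pi/2$.

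Balls of radius less than $\pi/2$ and their non-empty intersections are contractible, so the degree of the extension is well defined. We call it the \emph{degree} of $\phi$. It is unchanged by small perturbations and by homotopies, as long as these loops stay shorter than $2\pi$.

\begin{dfn}
Let $K$ be compact and let $Q$ have at most $n$ vertices. An \emph{$s$-net of size $n$} of $Q$ in $K$ is a map $\phi:\Gamma_Q^*\to K^*$ such that:
\begin{itemize}
\item for some triangulation $T$ of $K^*$ with at most $2n$ vertices, $\phi$ sends nodes to vertices and each $e^*$ to an edge path, possibly constant, of length $l_e\leq s\kappa_e(Q)$;
\item $\phi$ is a uniform limit of embeddings;
\item $\phi$ has non-zero degree.
\end{itemize}
\end{dfn}

When $T$ persists or is rescaled, we carry the net along by a homeomorphism respecting the triangulations. Only the lengths $l_e$ change.

\begin{oss}\label{small}
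The triangles of $T$ have diameter at most $s\pi$. Indeed, the extensions over the discs are $2$-chains with boundaries in the $1$-skeleton of $T$, and they add up to a non-zero multiple of $[K^*]$. So each triangle is covered by one of them. It follows that the perimeters are at most $2\pi-c(s)$ with $c(s)>0$, since triangles of perimeter tending to $2\pi$ have diameter tending to $\pi$.
\end{oss}

\begin{oss}\label{draw}
Let $G$ and $G^*$ be dual graphs on a sphere. A \emph{drawing} of another graph is an embedding transverse to $G$ and missing its vertices. Recording the crossings gives a map to $G^*$ that sends edges to edge paths and is a uniform limit of embeddings in the sphere. Conversely, every such map comes from a drawing: take a nearby embedding and straighten it near the points of $G\cap G^*$.
\end{oss}

\subsection{Convergence of nets}

In a sequence of nets, the polyhedra $Q_j$ might collapse or break into distant pieces. The next lemma locates a piece that survives. It adapts to Lorentzian signature an argument of Winter \cite{win}, based on Izmestiev's matrix \cite{izm}. We write $r_\xi=d(\xi,\cdot)$.

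\begin{lem}\label{zeros}
Let $Q$ be finite-volume with at most $n$ vertices, and let $\sigma<1$. Let $u:\Gamma_Q^*\to S^2\subseteq\R^3$ send each $e^*$ to a path of length at most $\sigma\kappa_e$. Define
$$\eta:\h\to\R^3,\qquad\eta(\xi)=\sum_fu(f)\int_f\cosh^{-3}r_\xi.$$
Every zero $\xi$ of $\eta$ satisfies $\int_Q\cosh^{-4}r_\xi\geq c(n,\sigma)>0$. The zeros form a compact set, whose total index is $\pm\deg u$.
\end{lem}
Notice that $\int_Q\cosh^{-4}r_\xi$ is the Euclidean volume of $Q$ in the Klein model centered at $\xi$.
\begin{proof}
Let $m_f$ be the normals of the faces, and let $\xi$ be interior to the cone $\mathcal C$ that they span. This interior contains $\h$. Let $v(h)$ be the affine volume of
$$\{x:\ip x\xi=-1,\ \ip{x}{m_f}\leq h_f\text{ for all }f\}.$$
Near $h=0$ it is a $C^2$ function \cite{izm}. Write $v,\alpha_f,A_{fg}$ for its value and its first and second derivatives at $0$. Then $\alpha_f>0$. For $f\neq g$, the entry $A_{fg}$ is a positive number $A_e$ if $f\cap g$ is an edge $e$, and is zero otherwise. Translating the polytope shows that $v(h)=v\,(1+\ip y\xi)^3$ when $h_f=\ip{y}{m_f}$. Therefore
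\begin{equation}\label{wach}
\sum_f\alpha_fm_f=3v\xi,\qquad\sum_{f,g}A_{fg}\ip{m_f}{m_g}=6v\ip\xi\xi.
\end{equation}
For $\xi\in\h$, center the model at $\xi$ and let $\bar m_f$ be the spatial part of $m_f$. Then $\alpha_f$ is the Euclidean area of $f$ divided by $|\bar m_f|$, and $A_e$ is the Euclidean length of $e$ divided by $|\bar m_f\times\bar m_g|$. In hyperbolic terms,
$$v=\int_Q\cosh^{-4}r_\xi,\qquad\alpha_f=\int_f\cosh^{-3}r_\xi,\qquad A_e\sin\kappa_e=\int_e\cosh^{-2}r_\xi.$$
So, up to a positive factor, $\eta=\sum\alpha_fu(f)$ extends to the interior of the polytope of rays of $\mathcal C$, whose $1$-skeleton is $\Gamma_Q^*$. When $\xi$ approaches a face of this polytope, \eqref{wach} forces the normalized weights to concentrate on the vertices of that face. The corresponding vectors $u(f)$ lie in an open hemisphere, and $\eta/|\eta|$ approaches their convex hull. Hence, near the boundary, $\eta/|\eta|$ is homotopic to the extension of $u$. This gives the total index.

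Now suppose $\eta(\xi)=0$. By the Brunn--Minkowski inequality, $(A_{fg})$ is negative semidefinite on the hyperplane orthogonal to $(\alpha_f)$. So $\sum A_{fg}\,u(f)\cdot u(g)\leq0$. Subtracting the second identity in \eqref{wach} gives
$$\sum_eA_e(\cos\sigma\kappa_e-\cos\kappa_e)\leq-3v\ip\xi\xi.$$
Thus $\xi$ is timelike, and we may take $\xi\in\h$. From now on $c$ denotes positive constants depending on $n$ and $\sigma$. Since $\cos\sigma\kappa-\cos\kappa\geq c\kappa\sin\kappa$, we get
$$c\sum_e\kappa_e\int_e\cosh^{-2}r_\xi\leq\int_Q\cosh^{-4}r_\xi.$$
Let $p$ be the point of $Q$ nearest to $\xi$, at distance $R$. On $Q$ the ratio $\cosh r_\xi/(\cosh R\cosh r_p)$ lies in $[1,2]$. Center the model at $p$, and let $v_p$ and $D\leq2$ be the Euclidean volume and diameter of $Q$. Then
$$c\cosh^2R\sum_e\kappa_e\int_e\cosh^{-2}r_p\leq v_p\leq D^3.$$
By the Euclidean inequality $M\geq\pi D$, some edge has Euclidean length at least $cD$ and Euclidean exterior angle at least $c$. Its middle third lies in a fixed compact subset of $\h$. This follows from $0\in Q$ if $D\leq\frac12$, and from the length bound otherwise. So this edge contributes at least $cD$ to the sum, and $cD\cosh^2R\leq v_p\leq D^3$.

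Hence $R$ is bounded, $D\geq c$ and $v_p\geq c$, which gives $v\geq c$. The zeros form a compact set because $Q$ has finite volume.
\end{proof}

\begin{lem}\label{limit}
Let $\phi_j$ be $s$-nets of size $n$ of compact polyhedra $Q_j$ in $K_j$, and let $K_j\to K$ with $K$ a compact polyhedron. Then there is a finite-volume polyhedron $Q$, with $\vol(Q)\leq\liminf\vol(Q_j)$, that has an $s$-net of size $n$ in $K$.
\end{lem}
\begin{proof}
We pass to subsequences freely, starting with one that realizes the lower limit. Assume that the $Q_j$ have the same dual graph $\Gamma^*$ and that their angles converge. By Remarks \ref{small} and \ref{conv}(b), the $\phi_j$, suitably parametrized, converge to a map $\phi$ into the $1$-skeleton of a triangulation of $K^*$ with at most $2n$ vertices. It is a limit of embeddings, it has non-zero degree, and its lengths satisfy $l_e\leq s\lim\kappa_e(Q_j)$.

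Compose $\phi$ with the map of Lemma \ref{cut}(i) to get $u:\Gamma^*\to S^2$. For some fixed $\sigma<1$ and all large $j$, Lemma \ref{zeros} applies to $Q_j$ and $u$. Call the resulting maps $\eta_j$. The volumes of the $Q_j$ are bounded in terms of $n$. So a ball of fixed radius about any zero of $\eta_j$ contains a definite volume of $Q_j$, and the zeros are covered by boundedly many balls of bounded radius.

The zeros therefore split into clusters of bounded diameter whose mutual distances tend to infinity. Some cluster has non-zero index. Move one of its points to the origin. The Euclidean volumes of the $Q_j$ are now bounded below, so the $Q_j$ converge in $\R^3$ to a finite-volume polyhedron $Q$ with at most $n$ vertices. The volume inequality is Fatou's lemma. After a fixed isometry, $0$ is interior to $Q$.

Draw $\Gamma_Q^*$ on $\partial Q$ in general position with respect to the limits of the vertices and edges of $Q_j$. Make it cross each edge of $Q$ along a short arc contained in a plane through $0$. Radial projection gives a drawing on $\partial Q_j$, hence a map $\iota:\Gamma_Q^*\to\Gamma^*$ as in Remark \ref{draw}. We may take $\iota$ independent of $j$.

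A crossing that tends to the interior of a face of $Q$ has exterior angle tending to $0$. Near the crossing with an edge $e$ of $Q$, the normals of the successive faces of $Q_j$ tend to points of the arc $e^*$. They do so in monotone order, by convexity of the plane section. So the angles crossed along the drawing of $e^*$ add up to $\kappa_e(Q)$ in the limit, and $\phi\circ\iota$ satisfies the length bounds of an $s$-net. It is also a limit of embeddings, because an embedding of the $3$-connected graph $\Gamma^*$ in a sphere extends to a homeomorphism of spheres.

It remains to find the degree. Two faces of $Q_j$ with two-dimensional limits in the same face of $Q$ are joined by a chain of edges of $\Gamma^*$ whose angles tend to $0$. So $\phi$ agrees on them. The faces have bounded area, and it follows that $\eta_j$ converges locally uniformly to the map $\eta$ associated with $Q$ and $u\circ\iota$. A large sphere encloses all the zeros of $\eta$, and for large $j$ it encloses exactly the chosen cluster. Hence $\eta$ has non-zero total index, and $\phi\circ\iota$ has non-zero degree by Lemma \ref{zeros}.
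\end{proof}

\section{The comparison theorem}\label{sec:comp}

\subsection{Related results}

We first explain how Theorem \ref{comp} differs from the known cases.

\textbf{The Schl\"afli formula cannot simply be integrated.}

The inequality follows from \eqref{schl} if $P$ and $Q$ are joined by a path along which the angles decrease. Such paths exist for compact non-obtuse polyhedra \cite{bez}, and for hyperideal polyhedra, whose angle vectors form a convex set \cite{bb}. In general the set of angle vectors is not convex \cite{diaz}. The flow of \cite{bel} continues through degenerations by changing the $1$-skeleton and the angles, so it does not end at a prescribed $Q$. Later work, such as \cite{ev}, estimates $\vol(\overline\Gamma)$ in combinatorial terms.

\textbf{The angles do not control the dual metric.}

The hypothesis compares only the sides of the cells, and a polygon with shorter sides can have longer diagonals and larger area. That equal angles force equal cells is already the Stoker conjecture. In their proof of it, Li and Xiang \cite{lx} record collapsed edges as distance bounds inside cells, and nets play a similar role here. The way we deduce rigidity from equality of volumes is due to Belletti \cite{belst}.

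\textbf{The maximum need not be attained.}

Maximizing a difference over pairs is the doubling of variables used for comparison principles in Hamilton--Jacobi theory. Our space of pairs is not compact. We recover compactness with Struwe's monotonicity trick \cite{str}, by working at a value of $s$ where the supremum is differentiable.

\subsection{Proof of the comparison theorem}

\begin{teo}\label{comp}
Let $P$ and $Q$ be proper polyhedra with the same $1$-skeleton. If $\theta_e(P)\geq\theta_e(Q)$ for every edge $e$, then $\vol(P)\leq\vol(Q)$. If $Q$ has no ideal vertices, equality holds only when $P$ and $Q$ are isometric.
\end{teo}

The proof rests on the following statement, which is proved in Subsection \ref{sec:key}.

\begin{prop}\label{key}
If $K$ and $Q$ are compact and $Q$ has an $s$-net in $K$ for some $s<1$, then $\vol(K)\leq\vol(Q)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{comp}]
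Let $I$ be the set of vertices that are not real in $Q$. By the angle sums, all other vertices are real in $P$ too. Let $\Gamma^I$ be the $1$-skeleton truncated at the vertices in $I$.

For small $\epsilon>0$ the polyhedron $(1+\epsilon)Q$ is proper, and its truncation $Q_\epsilon$ is compact with $1$-skeleton $\Gamma^I$. Its exterior angles are $\pi/2$ at the new edges and tend to $\kappa_e(Q)$ at the old ones. Also $\vol(Q_\epsilon)\to\vol(Q)$. Indeed, let $v$ be an ideal vertex and $v_\epsilon=(1+\epsilon)v$. For $x\in Q_\epsilon$ near $v$ we have
$$1-|x|^2\geq x\cdot(v_\epsilon-x)\geq c|x-v_\epsilon|,$$
so the density $(1-|x|^2)^{-2}$ is uniformly integrable.

Next, take the truncation of $P$ and cut off each remaining vertex of $I$ by a plane making exterior angles less than $\pi/2$ with its neighbors. At a real vertex $x$, some interior point of $x^*$ is at distance less than $\pi/2$ from all its corners, and we push that plane slightly inwards. At an ideal vertex, placed at $\infty$ in the upper half-space, we use a large hemisphere centered inside the cross-section of the cusp. This gives a compact polyhedron $K$ with $1$-skeleton $\Gamma^I$, whose volume is as close to $\vol(P)$ as we wish.

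Triangulate $K^*$ by diagonals of its cells, and multiply all edge lengths by $t<1$ close to $1$. By Lemma \ref{diff} the result is dual to a polyhedron $K_t$ near $K$. For small $\epsilon$, the copy of $\Gamma_K^*$ in $K_t^*$ is a $\sqrt t$-net of $Q_\epsilon$. Proposition \ref{key} gives $\vol(K_t)\leq\vol(Q_\epsilon)$. Letting $\epsilon\to0$ and then $t\to1$ proves the inequality.

Suppose now that the volumes are equal and that $Q$ has no ideal vertices. The angles are local coordinates near $Q$ \cite[Section 3.2]{bel}. If $\theta_e(Q)<\theta_e(P)$, a small increase of $\theta_e(Q)$ lowers $\vol(Q)$ and contradicts the inequality. So all angles agree, and the two truncations are compact polyhedra with the same $1$-skeleton and angles.

Using Lemma \ref{angles}, increase the exterior angle along one edge or face diagonal by the same small amount in both. The volumes stay equal, by the inequality applied in both directions. So by \eqref{schl} that edge or diagonal has the same length in both. Corresponding faces are therefore congruent and meet at equal angles, and $P$ and $Q$ are isometric.
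\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{sec:key}

Suppose there is a counterexample, and fix its size $n$. Let $m(s)$ be the supremum of $\vol(K)-\vol(Q)$ over all $s$-nets of size $n$ with $K$ and $Q$ compact. It is finite, since $K$ has at most $2n$ faces. It is non-decreasing in $s$, and positive for $s$ close to $1$. So we can fix $s<1$ such that $m(s)>0$ and $m$ is differentiable at $s$.

\textbf{Step 1.} \emph{The supremum $m(s)$ is attained by a net with $M(K)\leq s\,m'(s)$.}

Let $\delta>0$ be small. Take an $(s-\delta)$-net whose volume difference is at least $m(s-\delta)-\delta^2$. A vertex of $T$ that is not a cone point is a supporting plane that contains no face. Push these planes inwards, one after another, until each cuts out a tiny face. By Remark \ref{conv}(a) we obtain an $(s-\delta+\delta^2)$-net, with difference at least $m(s-\delta)-2\delta^2$, in which all vertices of $T$ are cone points.

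By Remark \ref{small} we can apply Lemma \ref{expand} for $1\leq t\leq s/(s-\delta+\delta^2)$. This interval has length $\delta/s+o(\delta)$, and each $K_t$ carries an $s$-net. So the volume increases by at most $m(s)-m(s-\delta)+2\delta^2$ over the interval. By the mean value theorem, $M(K_t)\leq s\,m'(s)+o(1)$ for some $t$.

As $\delta\to0$ we obtain a maximizing sequence $(K_j,Q_j)$ of $s$-nets with $\limsup M(K_j)\leq s\,m'(s)$. The $K_j$ have bounded diameter and volume bounded below. After isometries, they subconverge to a compact polyhedron $K$ with $M(K)\leq s\,m'(s)$. Lemma \ref{limit} gives an $s$-net $\phi$ of a finite-volume $Q$ in $K$, with $\vol(K)-\vol(Q)\geq m(s)$.

The map $\phi$ is also an $(s+C\epsilon)$-net of the compact polyhedron $(1-\epsilon)Q$, for some constant $C$. Hence
$$\vol(Q)-\vol((1-\epsilon)Q)\leq m(s+C\epsilon)-m(s)=O(\epsilon).$$
On the other hand, as $\lambda\to1$ from below,
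$$\frac{d}{d\lambda}\vol(\lambda Q)\longrightarrow\int_Q\frac{3+|x|^2}{(1-|x|^2)^3}\,dx.$$
This integral diverges at an ideal vertex $v$, because $1-|x|^2\leq2|x-v|$. So $Q$ is compact.

We keep this $K$ and $Q$ from now on. Every $s$-net of size $n$ of $Q$ in $K$ is \emph{tight}, meaning that $l_e=s\kappa_e(Q)$ for all $e$. Otherwise Lemma \ref{angles} would let us lower one $\kappa_e(Q)$, and with it $\vol(Q)$.

\textbf{Step 2.} \emph{The image of $\phi$ lies in $\Gamma_K^*$.}

Suppose that the image meets the interior of a cell $x^*$. It also meets $\partial x^*$, since it is connected and the degree is non-zero.

Assume first that $T$ has a vertex $z$ interior to $x^*$. Apply Lemma \ref{cut}(ii) and let $T$ persist. No $l_e$ increases, and one decreases by $c\tau^2$. So we can lower $\vol(Q)$ by $c'\tau^2$, with $c'>0$, while $K$ loses volume $O(\tau^3)$. This contradicts maximality.

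Therefore all vertices of $T$ used by $\phi$ lie on $\Gamma_K^*$, and $\phi$ uses an edge containing a chord of $x^*$. Triangulate the cells by diagonals, in such a way that this chord is not one of them. Multiply the edge lengths of this second triangulation by $1-\tau$. By Lemma \ref{diff}, the volume drops by $\tau M(K)+o(\tau)$.

Let $T$ persist, with its vertices on $\Gamma_K^*$ dividing the sides in fixed ratios. By Lemma \ref{chord}, each new length is at most $(1-\tau)l_e$, and one of them is smaller by a further $c\tau$. Lowering the corresponding angle of $Q$ by $c\tau$ gives a $(1-\tau)s$-net. Hence, for some $c'>0$,
$$m((1-\tau)s)\geq m(s)-\tau M(K)+c'\tau+o(\tau).$$
So $s\,m'(s)<M(K)$, which contradicts Step 1.

\textbf{Step 3.} \emph{Comparison of lengths.}

The vertices of $T$ subdivide $\Gamma_K^*$. Dually, replace each edge of $K$ by parallel copies, weighted by the lengths of the pieces, and call the resulting graph $G$. Its faces are bigons and faces of $K$. By Remark \ref{draw}, $\phi$ comes from a drawing of $\Gamma_Q^*$, and $l_e$ is the total weight crossed by $e^*$. All $l_e$ are positive. So in a face of $G$ each component of the drawing is an arc, or a star centered at one node.

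Give each crossing with $e^*$ the \emph{cost} $\ell_e(Q)/s$. We claim:
\begin{itemize}
\item[(a)] The length in $K$ of an edge of $G$ equals the total cost of its crossings.
\end{itemize}
Indeed, change its weight by a small $\tau$ of either sign. Change each $\kappa_e(Q)$ by $\tau/s$ times the number of its crossings with $e^*$. By Lemma \ref{angles}, both changes are realized by polyhedra, and the same drawing gives an $s$-net. By \eqref{schl}, the volume difference changes by $\frac\tau2(\text{length}-\text{cost})+o(\tau)$, which proves (a). In particular every edge of $G$ is crossed.

\begin{itemize}
\item[(b)] No arc cuts off from a face a region free of the drawing that contains no vertex. In a face of $K$, such a region cannot contain exactly one vertex either.
\end{itemize}
In the first case an isotopy removes two crossings. In the second, the net follows two consecutive sides of a subdivided cell, at an angle less than $\pi$. Replace them by the segment joining their other endpoints. This needs no new vertex, and the result is a limit of embeddings because the region is free. Both changes preserve the degree and contradict tightness.

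A face of $K$ without a node would contain an outermost arc. Every side is crossed, so this arc would contradict (b). In a bigon without a node all arcs join the two sides, by (b), so we merge the sides and add their weights. Now every face of $G$ contains a node. Hence $G$ has at most $2n-4$ faces, and there is room for one more vertex in $T$.

Consider a simple path $\sigma$ in a face of $G$ that joins two distinct vertices and is transverse to the drawing. We also allow $\sigma$ to pass through one node, separating two consecutive edges $e_1^*,e_2^*$ from the others. Such a passage costs $d/s$, where $d<\ell_{e_1}(Q)+\ell_{e_2}(Q)$ is the distance in $Q$ between the non-common endpoints of $e_1$ and $e_2$.
\begin{itemize}
\item[(c)] The distance in $K$ between the endpoints of $\sigma$ is at most its cost.
\end{itemize}
To see this, add $\sigma$ to $G$ with a small weight $\tau>0$. This bends $K$ along an edge or a diagonal. Change the angles of $Q$ as in (a). A passage through a trivalent node amounts to crossing the third edge. At any other node, split the node in two, and bend $Q$ by $\tau/s$ along the diagonal of length $d$. We get an $s$-net of size $n$, whose degree is unchanged for small $\tau$. Maximality and \eqref{schl} give (c).

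\textbf{Step 4.} \emph{The drawing is dual to the $1$-skeleton of $K$.}

First, no component in a face meets the same side twice. Otherwise some component meets it at two consecutive crossings, by an innermost choice. For an arc this contradicts (b). For a star, reroute the side through the node. This lowers its cost, and contradicts (a) and (c). A star has at least three legs, so it follows that $G$ has no bigons.

Suppose that a face contains more than one component. Then some arc $\beta$, disjoint from the drawing and with endpoints interior to sides, has components on both of its sides. By the previous paragraph, its endpoints lie on different sides of the face.

If these sides are adjacent, all components between $\beta$ and their common vertex are arcs. The one nearest to the vertex contradicts (b).

Otherwise the sides are $ab$ and $cd$, with $a,b,c,d$ distinct and in cyclic order. Follow these sides and $\beta$ to get paths from $a$ to $c$ and from $b$ to $d$. By (a), their costs add up to $|ab|+|cd|$. So (c) gives $|ac|+|bd|\leq|ab|+|cd|$, which is false in a convex quadrilateral.

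Hence each face contains a single star, which meets each side exactly once.

\textbf{Step 5.} \emph{The contradiction.}

We now know that $K$ and $Q$ have the same $1$-skeleton, and that
$$\kappa_e(K)=s\,\kappa_e(Q),\qquad\ell_e(K)=\ell_e(Q)/s.$$
Consider a corner of a face of $Q$, whose two edges span a triangle with sides $a,b$ and opposite side $d$. By (c), the corresponding triangle in $K$ has sides $a/s$, $b/s$ and at most $d/s$. Multiplying the sides of a hyperbolic triangle by $1/s>1$ strictly decreases its angles. So every face angle of $K$ is strictly smaller than the corresponding one of $Q$.

Fix a vertex, and let $\Sigma_K$ and $\Sigma_Q$ be its two cells. Rescale the metric of $\Sigma_K$ by $1/s$. The result is a CAT(1) polygon with the same side lengths as $\Sigma_Q$ and with all angles strictly larger. Its perimeter is less than $2\pi$. Reshetnyak's theorem then gives a convex spherical polygon with the same side lengths as $\Sigma_Q$ and with all angles strictly larger. This contradicts Cauchy's arm lemma, since opening the angles of a convex arc increases the distance between its endpoints. \qed

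\section{The maximum volume of projective polyhedra}\label{sec:all}

\begin{teo}\label{all}
Every projective polyhedron $P$ with $1$-skeleton $\Gamma$ satisfies $\vol(P)\leq\vol(\overline\Gamma)$.
\end{teo}

We associate with $P$ a representation of a reflection group, and apply the barycenter method of Besson, Courtois and Gallot \cite{bcg}. The Jacobian estimate is theirs. The point to prove is that the barycenter map covers the truncation.

\begin{proof}
Let $P^0$ be the truncation, which we may assume has interior points. An isometry moving any such point $y$ to $0$ keeps $P$ in $\R^3$, because $\ip{y}{(1,v)}<0$ for all vertices $v$. So assume that $0$ is interior to $P^0$. Write the plane of a face $f$ as $\{x\cdot p_f=1\}$, and put $p_v=v$ for each vertex. Then
$$P^0=\{x\in\h:x\cdot p_a\leq1\text{ for all vertices and faces }a\}.$$
Replacing $P$ by $\lambda P$ with $\lambda\to1$ and using Fatou's lemma, we may assume that $|p_a|\neq1$ for all $a$.

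The Lorentzian reflection in $(1,p_a)$ induces an isometry $\rho_a$ of $\h$. It is the reflection in a plane if $|p_a|>1$, and in the point $p_a$ if $|p_a|<1$. If $v\in f$, the two vectors are orthogonal, so $\rho_v$ and $\rho_f$ commute. Let $R$ be the truncation of $\overline\Gamma$ and let $W$ be its right-angled reflection group. The $\rho_a$ thus define a representation $\rho$ of $W$.

\textbf{The barycenter map.} Fix $q>2$. For $\gamma\in W$ put $z_\gamma=\rho(\gamma)0$. For $x\in\h$ let $\mu_\gamma(x)$ be proportional to $\cosh^{-q}d(x,\gamma0)$, with sum $1$; the series converges because $W$ is discrete. Put
$$b_\gamma(y)=\log\cosh d(y,z_\gamma)-\log\cosh d(0,z_\gamma).$$
Its gradient $\beta_\gamma$ has norm less than $1$, and its Hessian is $I-\beta_\gamma\otimes\beta_\gamma$. So $\sum\mu_\gamma(x)b_\gamma$ is strictly convex. It is also proper, and its minimum point $F(x)$ is a $C^1$ function of $x$.

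Let $\nu_\gamma$ be the gradient of $\log\cosh d(\cdot,\gamma0)$ at $x$. Put $H=\sum\mu_\gamma\beta_\gamma\otimes\beta_\gamma$ and $H'=\sum\mu_\gamma\nu_\gamma\otimes\nu_\gamma$; both have trace at most $1$. Differentiating $\sum\mu_\gamma\beta_\gamma=0$ gives $(I-H)\,dF=q\sum\mu_\gamma\beta_\gamma\otimes\nu_\gamma$. Hence
$$|\det dF|\leq q^3\sqrt{\det H'}\,\frac{\sqrt{\det H}}{\det(I-H)}\leq q^3\cdot\frac1{\sqrt{27}}\cdot\frac{\sqrt{27}}8=\Big(\frac q2\Big)^3.$$
For the bound on the fraction, increase the eigenvalues $h_i$ of $H$ until their sum is $1$. Then $\prod(1-h_i)\geq\frac89\sum_{i<j}h_ih_j\geq\frac89\sqrt{3h_1h_2h_3}$.

\textbf{The image of $R$.} We claim that $F(R)$ contains every interior point $y$ of $P^0$. Center the Klein model at $y$, keeping the notation $p_a,z_\gamma$ for the new coordinates. At $y$ we have $\beta_\gamma=-z_\gamma$. So we need a zero in $R$ of
$$Z(x)=\sum_\gamma\mu_\gamma(x)z_\gamma\in\R^3.$$
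Put $g_a(z)=p_a\cdot(z+\rho_az)$. If $z\cdot p_a=|p_a|\tanh u$, then $\rho_a$ replaces $u$ by $2u_a-u$ for some $u_a>0$. So $g_a$ is positive on the closed ball, except at $\pm p_a/|p_a|$ where it vanishes. On the face $a$ of $R$ the weights are invariant under the corresponding reflection. There we have
$$2\,p_a\cdot Z=\sum\mu_\gamma\,g_a(z_\gamma)>0.$$
For an edge $e=vw$ of $P$, let $p_e$ be its midpoint. As $x$ goes out the cusp $e$ of $R$, the reflections in the faces $v$ and $w$ move $x$ by a distance tending to $0$. So they change the weights by factors tending uniformly to $1$, and
$$4\,p_e\cdot Z=\sum\mu_\gamma\,(g_v+g_w)(z_\gamma)+o(1).$$
This is eventually positive, because $v$ and $w$ are not parallel.

Cut off the cusps far enough out. We obtain a ball whose boundary is tiled by regions indexed by the vertices, edges and faces $a$ of $P$, with $p_a\cdot Z>0$ on the region $a$. This tiling is dual to the barycentric subdivision of $\partial P$. Take a partition of unity $(\chi_a)$ supported close to the regions, and put $Y=\sum\chi_ap_a$. Then $Y\cdot Z>0$ on the boundary.

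The indices that occur at any given point belong to a flag $v\in e\subseteq f$. All of $p_v,p_e,p_f$ and the barycenter of $f$ have positive product with $p_f$. So we can move each $p_f$ to the barycenter of $f$ without creating a zero of $Y$. The resulting map onto $\partial P$ has degree $\pm1$. Hence $Z$ vanishes inside the ball, as claimed.

It follows that $\vol(P)\leq(q/2)^3\vol(R)$. Letting $q\to2$ completes the proof.
\end{proof}

\end{document}
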